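\documentclass{amsart}
\usepackage[margin=1.3in]{geometry}
\usepackage[shortlabels]{enumitem}
\usepackage{amssymb,amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\sgn}{sgn}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\V}{\mathbb{V}}
\newcommand{\bL}{\mathbf{L}}
\newcommand{\cA}{\mathcal{A}}
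\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\ocM}{\overline{\mathcal{M}}}
\newcommand{\GSp}{\mathrm{GSp}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\tors}{\mathrm{tors}}

\title[Motives of unbounded rank on moduli spaces of stable curves]{Polynomial identities and motives of unbounded rank on moduli spaces of stable curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that, for each fixed $g\geq 3$, the Galois representations in the cohomology of $\ocM_{g,n}$ do not lie in the tensor category generated by representations of any bounded dimension. Thus the simple summands of the motive of $\ocM_{g,n}$ have unbounded rank as $n$ grows. In contrast with genus $1$ and $2$, they cannot be built from Siegel modular forms of bounded degree. The proof transports polynomial identities from the completed cohomology of $\cM_3$ to its boundary strata, and ends with a point count on $\cM_{0,6}$.
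\end{abstract}

\maketitle

\section{Introduction}

The work of Eichler, Shimura and Deligne expresses the cohomology of $\ocM_{1,n}$ in terms of the $2$-dimensional Galois representations attached to cusp forms \cite{Deligne71}. In genus $2$, Faber and van der Geer conjectured, and Petersen proved, that it suffices to add the $4$-dimensional representations attached to Siegel cusp forms of degree $2$ \cite{FvdG04, Petersen15}. In higher genus, the known results concern small degree or few marked points. Bergstr\"om, Faber and Payne showed that $\ocM_{4,n}$ has polynomial point count for $n\leq 3$ and that $H^k(\ocM_{g,n})$ vanishes for odd $k\leq 9$ \cite{BFP24}. Later results, such as \cite{CLP24, BCPS26}, likewise find only the motives of small rank predicted by the Langlands program; see the survey \cite{Payne26}.

It is natural to ask whether, in each fixed genus, modular forms on finitely many groups account for all of the cohomology. In genus $3$, the symplectic local systems $\V_\lambda$ with $|\lambda|$ even are governed by $\cA_3$ and its Siegel modular forms \cite{BFG14}. Those with $|\lambda|$ odd have no cohomology on $\cA_3$. For these, point counts of Bergstr\"om, Faber and van der Geer indicate new \emph{Teichm\"uller motives}, the first of which appear to have rank $6$; see \cite{CFG20}. We show that no finite list of groups can suffice.

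Let $\Gamma:=\Gal(\overline\Q/\Q)$. Write $\cT_N$ for the smallest class of representations of $\Gamma$ over $\overline\Q_2$ that contains all continuous representations of dimension at most $N$ and is closed under direct sums, tensor products and subquotients.

\begin{theorem}\label{thm:main}
Fix $g\geq 3$ and $N\geq 1$. For all sufficiently large $n$, the Galois representation $H^\bullet((\ocM_{g,n})_{\overline\Q},\overline\Q_2)$ does not belong to $\cT_N$.
\end{theorem}

\noindent For $g\leq 2$, the semisimplification of this representation belongs to $\cT_4$ for all $n$, by the results recalled above. From now on, all cohomology is taken over $\overline\Q$.

Andr\'e's category of pure motives is semisimple and has $2$-adic realizations \cite{Andre96}. Working in this category, with coefficients in $\overline\Q$, we deduce the following.

\begin{corollary}\label{cor:motives}
Fix $g\geq 3$. There is no $N$ such that the motives of all $\ocM_{g,n}$ lie in the tensor category generated by motives over $\Q$ of rank at most $N$. In particular, their simple summands have unbounded rank.
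\end{corollary}

The large representations occur already on the open moduli space. Let
\[
H_\lambda:=\mathrm{im}\big(H^6_c(\cM_3,\V_\lambda)\to H^6(\cM_3,\V_\lambda)\big)
\]
be the $2$-adic inner cohomology, which is pure of weight $|\lambda|+6$.

\begin{theorem}\label{thm:inner}
For every $N$ there is a $\lambda$, with $|\lambda|$ odd, such that
\begin{enumerate}[(i)]
\item $H_\lambda\otimes\overline\Q_2$ does not belong to $\cT_N$, and
\item the action of $\Gamma$ on it does not factor through a connected reductive group whose simple factors have dimension at most $N$.
\end{enumerate}
\end{theorem}

\begin{remark}
These statements are unconditional, but they concern the representations themselves and not their semisimplifications. The two are expected to agree, and do agree if the Tate conjecture holds \cite{Moonen19}. In that case Theorem~\ref{thm:main} becomes a statement about the point counts $\#\ocM_{g,n}(\F_q)$; we do not prove that version unconditionally. We also give no bound on $n$, and we do not exclude a description by Siegel modular forms whose degree grows with $n$.
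\end{remark}

Here is the idea of the proof. Bounded rank forces the elements of $\Gamma$ and their logarithms to satisfy a polynomial identity on every $H_\lambda$. By density, the identity holds on the torsion-free part of the completed cohomology of $\cM_3$. A weight argument shows that it then passes to the strata of irreducible curves with one, two and three nodes. The last of these is a finite quotient of $\cM_{0,6}$, where completed cohomology interpolates the cohomology of Kummer sheaves. The identity forces certain Galois traces to be constant in this family. However, one member is of Tate type, while another contains a modular form without complex multiplication.

\begin{remark}
Completed cohomology is due to Emerton; see \cite{CE12}, and \cite{Reinecke19} for moduli of curves. Approximating boundary classes by cuspidal ones is a central idea in \cite{Scholze15}. That approximation is equivariant for Hecke operators, which are not available on $\cM_3$, and ours is equivariant for $\Gamma$. The growth estimates in \S\ref{sec:iwasawa} are in the spirit of Harris's theorem; see \cite{BLLS14}. The family in \S\ref{sec:three} is an analogue of Ihara's power series for Jacobi sums \cite{Ihara86}.
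\end{remark}

\section{Reduction to polynomial identities}\label{sec:identities}

Throughout, $\ell=2$. We keep the letter $\ell$ because its value matters only in \S\ref{sec:three}. Consider the Capelli polynomial evaluated on powers of $x$:
\[
c_N(x;y_1,\dots,y_N):=\sum_{\pi}\sgn(\pi)\,x^{\pi(0)}y_1x^{\pi(1)}\cdots y_Nx^{\pi(N)},
\]
where $\pi$ runs over the permutations of $\{0,\dots,N\}$. The following lemma is standard.

\begin{lemma}\label{lem:capelli}
Let $E$ be a finite-dimensional representation of $\Gamma$ over $\overline\Q_\ell$, and let $x\in\Gamma$. If the minimal polynomial of $x$ on $E$ has degree at most $N$, then $c_N(x;y)$ kills $E$ for all $y\in\Gamma^N$. The converse holds if $E$ is irreducible.
\end{lemma}

\begin{proof}
The first claim holds because $c_N$ is alternating in $1,x,\dots,x^N$. For the converse, Burnside's theorem lets us take arbitrary $y_i\in\End E$. Every linear map $\End E\to\End E$ is a sum of maps $z\mapsto uzv$. Hence $\sum\sgn(\pi)\,\varphi_0(x^{\pi(0)})\cdots\varphi_N(x^{\pi(N)})=0$ for all such linear maps $\varphi_i$. If the powers of $x$ were independent, we could take $\varphi_i(x^j)=\delta_{ij}$ and obtain $1=0$.
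\end{proof}

Let $\cE$ be the algebra obtained from $\Q_\ell[\Gamma]$ by freely adjoining a symbol $L_\gamma$ for each $\gamma\in\Gamma$. It acts on every continuous finite-dimensional representation, with $L_\gamma$ acting as
\begin{equation}\label{eq:log}
\log\gamma=\lim_{k\to\infty}(\gamma^{k!}-1)/k!.
\end{equation}

\begin{definition}
Let $\cI\subset\Q_\ell[\Gamma]$ be the two-sided ideal generated by all $c_8(x;y_1,\dots,y_8)$, with $x,y_i\in\Gamma$. We use the same letter for the ideal it generates in $\cE$. A representation is \emph{tame} if it is killed by a power of $\cI$. Let $\cJ_N\subset\cE$ be the two-sided ideal generated by all
\[
c_N(\Ad x;\Ad y_1,\dots,\Ad y_N)(L_\gamma),\qquad x,y_i,\gamma\in\Gamma.
\]
\end{definition}

\noindent Being killed by either ideal is unaffected by Tate twists. The rest of the paper proves the following.

\begin{proposition}\label{prop:key}
There is no $N$ such that $\cJ_N$ kills $H_\lambda$ for all $\lambda$ with $|\lambda|$ odd.
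\end{proposition}

\begin{proof}[Proof that Theorem~\ref{thm:inner} follows from Proposition~\ref{prop:key}]
On a tensor product $\bigotimes E_i$ with $\dim E_i\leq N$, the operator $\log\gamma$ is a sum of terms in the spaces $\End E_i$. These are stable under $\Ad\Gamma$ and have dimension at most $N^2$. By Lemma~\ref{lem:capelli}, $\cJ_{N^2}$ kills the tensor product, and hence every object of $\cT_N$. It also kills any representation that factors through a group as in (ii), since the Lie algebra of such a group is a sum of invariant subspaces of dimension at most $N$.
\end{proof}

\begin{proof}[Proof that Theorem~\ref{thm:main} follows from Theorem~\ref{thm:inner}]
Let $n=|\lambda|$. Then $H_\lambda$ is a summand of the inner cohomology of the $n$-th fiber power of the universal curve over $\cM_3$. This fiber power is smooth, and it receives a proper birational map from an open substack of $\ocM_{3,n}$. So $H_\lambda$ is a subquotient of $H^\bullet(\ocM_{3,n})$.

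For $g\geq 4$, consider the smooth divisor $i\colon\ocM_{3,n+1}\times\ocM_{g-3,2}\hookrightarrow\ocM_{g,n+1}$, and let $\pi\colon\ocM_{3,n+1}\to\ocM_{3,n}$ forget the attaching point. For $\alpha\in H^\bullet(\ocM_{3,n})$, the class $i^*i_*(\pi^*\alpha\otimes1)$ has K\"unneth component $-\psi_{n+1}\pi^*\alpha\otimes 1$, and $\pi_*(\psi_{n+1}\pi^*\alpha)=(n+4)\alpha$. Thus $H^\bullet(\ocM_{3,n})(-1)$ embeds in $H^\bullet(\ocM_{g,n+1})$. Finally, pullback under forgetful maps is injective.
\end{proof}

\section{Approximate exactness for Iwasawa modules}\label{sec:iwasawa}

Let $G$ be a compact $\ell$-adic Lie group of dimension $\nu$, and put $\Lambda=\Lambda_G:=\Z_\ell[[G]]\otimes\Q_\ell$. Fix a uniform open normal subgroup $K\subset G$, and let $K_k:=K^{\ell^k}$. The associated graded ring of $\F_\ell[[K]]$ is $P=\F_\ell[x_1,\dots,x_\nu]$ \cite[Chapter~7]{DDMS99}.

By a \emph{module} we mean a finitely generated right $\Lambda$-module $M$ with a commuting action of $\Gamma$ that preserves, and is continuous on, some $\Z_\ell[[G]]$-lattice $M_0$. The \emph{codimension} of $M$ is that of the support of the $P$-module $\mathrm{gr}(M_0/\ell)$. It equals the least $i$ such that $\Ext^i_\Lambda(M,\Lambda)\neq0$; see \cite[\S5]{AB06}. A module is \emph{torsion} if its codimension is at least $1$, and \emph{small} if its codimension is at least $2$. Torsion-free modules embed in free $\Lambda$-modules. Let $\cC$ be the quotient of the category of modules by the small ones. Torsion modules have finite length in $\cC$.

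\subsection{Specialization at finite level}
Fix a finite-dimensional continuous representation $V$ of $G$, and put $W_k:=V\otimes\Q_\ell[G/K_k]$.

\begin{lemma}\label{lem:growth}
If $M$ is small, or if $i\geq2$, then $\dim\Tor_i^\Lambda(M,W_k)=O(\ell^{k(\nu-2)})$.
\end{lemma}

\begin{proof}
By Shapiro's lemma we may replace $G$ by $K$. Modulo $\ell$, a lattice in $V$ is an iterated extension of trivial representations. Reducing modulo $\ell$ and passing to associated graded modules bounds the dimension by
\[
\dim V\cdot\dim\Tor_i^P\big(M',P/(x_1^q,\dots,x_\nu^q)\big),\qquad M'=\mathrm{gr}(M_0/\ell),\quad q=\ell^k.
\]
This is $O(q^{\dim M'})$ by \cite[Proposition~1]{Seibert89}, which settles the first case. For $i\geq2$, a first syzygy of $M'$ is torsion-free. So it is either zero or an extension of an ideal $\mathfrak b$ by a free module \cite[VII, \S4.9]{Bourbaki}. Since $P$ is factorial, we may take $\dim P/\mathfrak b\leq\nu-2$. Then $\Tor_i^P(M',-)$ embeds in $\Tor_i^P(P/\mathfrak b,-)$, and the same estimate applies.
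\end{proof}

Consider sequences of finite-dimensional representations of $\Gamma$ indexed by $k$, modulo the sequences of dimension $O(\ell^{k(\nu-2)})$. By Lemma~\ref{lem:growth}, the formula
\[
F_i(M):=\big(\Tor_i^\Lambda(M,W_k)\big)_k,\qquad i=0,1,
\]
defines functors from $\cC$ to this quotient category. A short exact sequence in $\cC$ gives a six-term exact sequence; in particular $F_1$ is left exact.

Call a torsion object of $\cC$ \emph{split} if it becomes semisimple after forgetting $\Gamma$ and restricting to $K$. The connecting maps depend only on the underlying $\Lambda_K$-modules. Hence $F_0$ and $F_1$ are exact on subquotients of a split object.

\begin{lemma}\label{lem:split}
Let $T\in G$ generate a closed subgroup $\langle T\rangle\cong\Z_\ell$, and act unipotently on $V$. Suppose that the generators of $\langle T\rangle\cap K$ are not $\ell$-th powers in $K$. Put $S_T:=\Lambda/(T-1)\Lambda$. If the $\Lambda$-module underlying $M\in\cC$ is a nonzero subquotient of some $S_T^b$, then $M$ is split, and for $i=0,1$ the $k$-th term of $F_i(M)$ has dimension at least
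\[
\dim V^T\cdot\ell^{k(\nu-1)}-O(\ell^{k(\nu-2)}).
\]
\end{lemma}

\begin{proof}
Over $K$, the module $S_T$ is a direct sum of modules $\Lambda_K/(t-1)\Lambda_K$, where $t$ is conjugate to a generator of $\langle T\rangle\cap K$. Such a $t$ belongs to a minimal generating set of $K$. So this summand has graded module $P/(x_1)$, of multiplicity one, and is simple modulo small modules. Its $\Tor_1$ and $\Tor_0$ are the kernel and cokernel of $t-1$ on $V\otimes\Q_\ell[K/K_k]$. Since $t$ is unipotent on the first factor and has order $\ell^k$ in $K/K_k$, both have dimension $\dim V^T\cdot\ell^{k(\nu-1)}$.
\end{proof}

\begin{lemma}\label{lem:nontame}
Let $C\in\cC$ be simple, split and not tame. Then, for all $s$ and $i=0,1$, we have $\cI^sF_i(C)=F_i(C)$, and no nonzero subobject of $F_i(C)$ is killed by $\cI^s$.
\end{lemma}

\begin{proof}
The subobject $\cI^sC$ and the common kernel of $\cI^s$ are stable under $\Gamma$, so they are $C$ and $0$. Thus finitely many elements of $\cI^s$ define a surjection $C^t\to C$ and an injection $C\to C^t$. Both split over $\Lambda_K$, so they remain surjective and injective after applying $F_i$.
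\end{proof}

\subsection{Logarithms}
Let $D=D(G)$ be the algebra of locally analytic distributions on $G$. It is faithfully flat over $\Lambda$ \cite[Theorem~5.2]{ST03}. It is an inverse limit of noetherian Banach algebras $D_r$, and $M\otimes_\Lambda D=\varprojlim M\otimes_\Lambda D_r$ for every module $M$. By continuity, $\gamma^{k!}-1$ has operator norm tending to $0$ on each $M\otimes_\Lambda D_r$. Hence the limit \eqref{eq:log} exists, and $\cE$ acts on $M\otimes_\Lambda D$. This action is functorial in $M$, and it induces the usual action on $M\otimes_\Lambda W$ for every finite-dimensional continuous representation $W$ of $G$.

Fix $N$. Say that $M$ is \emph{negligible} if a power of $\cJ_N\cI$ kills $M\otimes_\Lambda D$. Tame modules are negligible. By flatness, negligible modules are closed under subquotients and extensions.

\begin{lemma}\label{lem:pure}
Let $(S,c)$ be $(\Lambda,1)$ or $(S_T,2)$. Suppose that $M$ embeds $\Lambda$-linearly in some $S^b$, and has a finite filtration whose graded pieces are negligible or have codimension at least $c$. Then $M$ is negligible.
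\end{lemma}

\begin{proof}
Put $\Phi(E):=\Hom_D(E\otimes_\Lambda D,S\otimes_\Lambda D)$. This is left exact in $E$, and $\cE$ acts on it by precomposition. If $E$ has codimension at least $c$, then $\Ext^i_\Lambda(E,D)=0$ for $i<c$, by flatness. Since $S\otimes_\Lambda D$ has a finite free resolution of length $c-1$, we get $\Phi(E)=0$. So a power of $\cJ_N\cI$ kills $\Phi(M)$. The elements of $\Phi(M)$ separate the points of $M\otimes_\Lambda D$.
\end{proof}

\section{The contribution from the boundary}\label{sec:boundary}

\subsection{Completed cohomology}
Let $X$ be a smooth stack over $\Q$, one of the moduli stacks of curves below, with a $G$-torsor. A profinite left $\Z_\ell[[G]]$-module $W$ defines a local system on $X$. We always tensor its cohomology with $\Q_\ell$; it may be computed on a finite Galois cover by a scheme, by taking invariants.

The regular representation gives a local system $\bL$ of right $\Lambda$-modules. Computing with a finite cell complex shows that $H^j(X,\bL)$ and $H^j_c(X,\bL)$ are modules in the sense of \S\ref{sec:iwasawa}. Resolving $W$ gives a $\Gamma$-equivariant spectral sequence
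\begin{equation}\label{eq:ss}
\Tor_i^\Lambda(H^j(X,\bL),W)\Longrightarrow H^{j-i}(X,W),
\end{equation}
and similarly with compact supports. The ring $\Lambda$ has finite global dimension.

Suppose that $X$ has affine coarse space, of dimension $d$. By the Andreotti--Frankel theorem and Poincar\'e duality, the two kinds of cohomology are computed by complexes of projective modules in degrees $[0,d]$ and $[d,2d]$. Hence
\begin{equation}\label{eq:affine}
\begin{gathered}
H^j(X,\bL)=0\ \text{ for } j>d,\qquad H^j_c(X,\bL)=0\ \text{ for } j<d,\\
H^d_c(X,\bL)\text{ is torsion-free},\qquad H^d(X,\bL)\otimes_\Lambda W=H^d(X,W).
\end{gathered}
\end{equation}

\begin{lemma}\label{lem:density}
Suppose that \eqref{eq:affine} holds and that $G$ is a closed subgroup of $\GL_m(\Z_\ell)$. Let $I$ be the image of $H^d_c(X,\bL)$ in $H^d(X,\bL)/\tors$. If $\delta\in\cE$ kills the inner cohomology in degree $d$ of every algebraic representation $V$ of $G$, then $\delta$ kills $I\otimes_\Lambda D$.
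\end{lemma}

\begin{proof}
Take $x\in I\otimes_\Lambda D$ and $\varphi\in\Hom_\Lambda(H^d(X,\bL),\Lambda)$. The image of $H^d_c(X,\bL)\otimes V$ in $H^d(X,\bL)\otimes V=H^d(X,V)$ lies in the inner cohomology. So the distribution $\varphi(\delta x)\in D$ acts by zero on every $V$. It therefore kills all polynomial functions, which are dense in the locally analytic functions on $G$. Thus $\varphi(\delta x)=0$ for all $\varphi$, and $\delta x=0$.
\end{proof}

\subsection{Degenerate strata are tame}
We use the standard description of the monodromy near a stratum of stable curves with dual graph $\Theta$; see \cite[Chapter~III, \S8]{FC90}. An edge $e$ defines a linear form $x_e$ on $H_1(\Theta)$. Its inertia group acts through the transvection in the vanishing cycle, which corresponds to the quadratic form $x_e^2$.

Modulo inertia, the monodromy is a product of contributions from the vertices. Let $D_v$ be the image of $H_1(\Theta)$ in the group of degree zero divisors on the normalized component $C_v$. The contribution of $v$ is given by the Tate module of the Jacobian of $C_v$, the classes of the divisors in $D_v$, and their pairings. In genus $0$, the pairings are cross-ratios. Call $v$ \emph{light} in the following cases, where we also list the group through which it contributes modulo inertia.
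\begin{enumerate}[(a)]
\item $g_v\in\{1,2\}$ and $D_v=0$. The group is $\GSp_{2g_v}(\Z_\ell)$.
\item $g_v=1$ and $D_v=\Z(p-q)$. The group is $\Z_\ell^2\rtimes\GL_2(\Z_\ell)$.
\item $g_v=0$ and $D_v$ is spanned by $p-q$ and $p'-q'$, for four distinct points. The group is $\Z_\ell(1)\rtimes\Z_\ell^\times$, through the Kummer torsor of their cross-ratio.
\item $g_v=0$ and $D_v$ is supported on at most three points. The group is $\Z_\ell^\times$, through the cyclotomic character.
\end{enumerate}
The omitted pairings contribute only combinations of the forms $x_e^2$, and so are absorbed by inertia.

In genus at most $2$, every vertex is light. Call a stable graph of genus $3$ \emph{degenerate} if it can be disconnected by removing one or two edges. If there is a separating edge, both sides have genus at most $2$. Otherwise both sides of the cut have genus $1$, and joining the two loose ends of either side gives a graph of genus $2$ with the same groups $D_v$. So all vertices of a degenerate graph are light.

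\begin{proposition}\label{prop:tame}
Let $Z=\prod_v\cM_{g_v,n_v}$, where all $v$ are light and $\sum g_v\leq3$. Let $H$ be the fiber product of the groups above over $\Z_\ell^\times$. Then $H^\bullet_c(Z,W)$ is tame for every profinite $H$-module $W$.
\end{proposition}

\begin{proof}
We first use the Leray spectral sequence to simplify the factors one at a time. If we forget a point that does not occur in $D_v$, the direct images of $W$ are filtered by Tate twists of $W$ and of $W\otimes H^1(C_v)$, which are again $H$-modules. In case (b) this leaves $\cM_{1,2}$, and $W$ extends over the zero section of the universal elliptic curve. So its direct images on $\cM_{1,1}$ are built from $H^\bullet(\Z_\ell^2,W)$ and the restriction of $W$ to that section. In case (c) we are left with $\Gm\smallsetminus\{1\}$, and $W$ extends to $\Gm$. Its cohomology is built from $H^\bullet(\Z_\ell(1),W)$ and the stalk at $1$. In each case we obtain modules for the group of the new base.

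We may therefore assume that $Z$ is a product of copies of $\cM_{1,1}$ and $\cM_2$, and so is affine. By \eqref{eq:ss}, we may also take $W=\bL$. If $Z$ is a point, then $\Gamma$ acts through an abelian quotient and $\cI$ acts by zero. In general, we induct on $d=\dim Z$. The boundary strata of $Z$ have light vertices, so the cone of $R\Gamma_c(Z,\bL)\to R\Gamma(Z,\bL)$ has tame cohomology. By \eqref{eq:affine}, $H^j_c(Z,\bL)$ is then tame for $j\neq d$.

For $j=d$ we use the congruence relation \cite{Deligne71}, \cite[Chapter~VII, \S4]{FC90}. It says that, on the inner cohomology of $\V_\lambda$ on $\cA_h$, Frobenius at $p\neq\ell$ satisfies a monic polynomial of degree $2^h$ with coefficients in the Hecke algebra. This algebra acts semisimply and commutes with $\Gamma$. By the Chebotarev density theorem, every element of $\Gamma$ has minimal polynomial of degree at most $2^h$ on each Hecke eigenspace. Since $\cM_2$ is open in $\cA_2$ and $\sum g_v\leq3$, the ideal $\cI$ kills the inner cohomology of every algebraic representation on $Z$.

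By Lemma~\ref{lem:density} and the tameness of the boundary, a power of $\cI$ maps $H^d_c(Z,\bL)$ into its torsion submodule. That submodule is zero.
\end{proof}

\subsection{Strata of irreducible curves}
For $0\leq r\leq3$, put
\[
X_r:=[\cM_{3-r,2r}/(\Z/2)^r],\qquad j\colon X_r\hookrightarrow\overline X_r:=[\ocM_{3-r,2r}/(\Z/2)^r].
\]
Thus $X_r$ has dimension $d=6-r$, and parametrizes irreducible curves of genus $3$ with $r$ ordered nodes. Let $e_1,e_2,e_3$ be the first half of a symplectic basis of $\Z_\ell^6$, with transvections $T_1,T_2,T_3$. Define
\[
G_r:=\{g\in\GSp_6(\Z_\ell): ge_i=\pm e_i\text{ for }i\leq r\}\,/\,\langle T_1,\dots,T_r\rangle .
\]
The cohomology of a smoothing, modulo inertia, gives a $G_r$-torsor on $X_r$. The stack $X_{r+1}$ is the open stratum of a boundary divisor of $\overline X_r$. Its inertia is generated by $T_{r+1}$, and the torsor that it inherits is the one just defined.

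The element $-1\in G_r$ is central. \emph{From now on we replace $\bL$, and all other coefficients on $X_r$, by the summand on which it acts as $-1$.} Then \eqref{eq:affine} holds for each $X_r$. Indeed, $X_2$ and $X_3$ are affine. On $X_0$ and $X_1$, the hyperelliptic involution acts as $-1$, so the hyperelliptic locus contributes nothing. Its complement in $X_0$ is the affine moduli space of smooth plane quartics. Its complement in $\cM_{2,2}$ has fiber over $[C]\in\cM_2$ the preimage in $C\times C$ of the complement of the diagonal in $\mathbb P^1\times\mathbb P^1$, and is affine as well.

Put $\partial^i(X_r):=H^i(\overline X_r\smallsetminus X_r,Rj_*\bL)$, so that we have a long exact sequence
\begin{equation}\label{eq:les}
\cdots\to H^i_c(X_r,\bL)\to H^i(X_r,\bL)\to\partial^i(X_r)\to H^{i+1}_c(X_r,\bL)\to\cdots.
\end{equation}
Let $B^i:=\bigoplus_Y H^i_c(Y,Rj_*\bL)$, where $Y$ runs over the boundary strata of codimension one whose graphs are not degenerate.

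\begin{lemma}\label{lem:boundary}
Each $\partial^i(X_r)$ has a finite filtration with tame or torsion graded pieces. For $r\leq2$, the object $B^i$ of $\cC$ is split, and $B^i\to\partial^i(X_r)$ has tame kernel and cokernel in $\cC$.
\end{lemma}

\begin{proof}
We filter by strata. Degenerate strata contribute tame modules, by Proposition~\ref{prop:tame}. In a nondegenerate graph, Menger's theorem gives for each edge $e$ two cycles whose only common edge is $e$. So the forms $x_e^2$ are linearly independent. Hence, on a nondegenerate stratum of codimension $c$, the inertia group $A\cong\Z_\ell^c$ embeds in $G_r$. The only nonzero direct image of $\bL$ there is $R^cj_*\bL$, whose stalk is the module of coinvariants $\Lambda_A$. This has codimension $c$, so the cohomology of the stratum has codimension at least $c$.

It remains to show that $B^i$ is split. For $r\leq2$, the strata $Y$ are $X_{r+1}$ and, when $r=2$, the stratum of curves with components of genus $1$ and $0$ meeting in three points. The inertia generator $T$ is the transvection in $e_{r+1}$ or in $e_1\pm e_2$. It is primitive modulo $T_1,\dots,T_r$, so it satisfies the hypothesis of Lemma~\ref{lem:split}. If $\bL_Y$ denotes the regular local system for the group $G_Y$ of $Y$, then
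\begin{equation}\label{eq:induced}
H^i_c(Y,Rj_*\bL)=H^{i-1}_c(Y,\bL_Y)(-1)\otimes_{\Lambda_{G_Y}}S_T .
\end{equation}
The functor $-\otimes_{\Lambda_{G_Y}}S_T$ is exact, and takes torsion modules to small ones. So \eqref{eq:induced} is a submodule of some $S_T^b$ modulo small modules, and Lemma~\ref{lem:split} applies.
\end{proof}

\section{Inductive argument}\label{sec:induction}

Fix $r\leq2$. Write $X=X_r$, $Y=X_{r+1}$, $G=G_r$, $T=T_{r+1}$ and $d=6-r$. Let $B:=H^d_c(Y,Rj_*\bL)$, which is a summand of $B^d$. The next proposition is the main step.

\begin{proposition}\label{prop:link}
Every composition factor $C$ of $B$ in $\cC$ that is not tame is a subquotient of $H^d(X,\bL)/\tors$.
\end{proposition}

\begin{proof}
Let $V$ be the $m$-th symmetric power of $H^1$ of the normalization of the universal curve over $X$. This representation of $G$ defines a local system that is pure of weight $m$. We use it to define $W_k$, $F_0$ and $F_1$, and we measure weights using Frobenius at a fixed odd prime. By \eqref{eq:ss} and Lemma~\ref{lem:growth}, $F_1(H^d(X,\bL))$ is a quotient of the sequence $H^{d-1}(X,W_k)$, and $F_0(H^{d+1}_c(X,\bL))$ embeds in the sequence $H^{d+1}_c(X,W_k)$. Deligne's bounds \cite{Deligne80} therefore give:
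\begin{equation}\label{eq:weights}
\begin{gathered}
F_1(H^d(X,\bL))\text{ has weights}\geq m+d-1,\\
F_0(H^{d+1}_c(X,\bL))\text{ has weights}\leq m+d+1.
\end{gathered}
\end{equation}
Here, as always for sequences, we disregard $O(\ell^{k(\nu-2)})$ eigenvalues.

\medskip

\emph{Step 1: for large $m$, $F_1(C)$ violates the first bound and $F_0(C)$ violates the second.} On $Y$, the cohomology sheaves of $Rj_*W_k$ are $W_k^T$ and $(W_k)_T(-1)$. Since $Y$ satisfies \eqref{eq:affine} in dimension $d-1$, we find
\[
F_1(B)=H^{d-1}_c(Y,W_k^T).
\]
Let $B^*:=H^{d-1}(Y,\bL_Y)(-1)\otimes S_T$. The kernel of $B\to B^*$ is tame in $\cC$, by Lemma~\ref{lem:boundary} applied to $Y$. So $C$ is also a subquotient of the split object $B^*$, and
\[
F_0(B^*)=H^{d-1}(Y,(W_k)_T)(-1).
\]
Thus $F_1(C)$ and $F_0(C)$ are subquotients of these two sequences.

We have $W_k^T=V^T\otimes\Q_\ell[G/K_k]^T$, where the second factor has finite monodromy and rank $O(\ell^{k(\nu-1)})$. The same holds for coinvariants. The local systems $V^T$ and $V_T$ are filtered by pure pieces, of weights $m-i$ and $m+i$ respectively, for $0\leq i\leq m$. The pieces with $i>0$ contribute weights less than $m+d-1$ to $F_1(B)$, and weights greater than $m+d+1$ to $F_0(B^*)$.

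With $h=3-r$, the pieces with $i=0$ have rank $\frac{2h-2}{m+2h-2}\dim V^T$. They therefore contribute at most
\[
c\cdot\frac{2h-2}{m+2h-2}\,\dim V^T\cdot\ell^{k(\nu-1)}
\]
eigenvalues, where $c$ is independent of $m$ and $k$. For large $m$, this is less than half of the lower bound of Lemma~\ref{lem:split}. Fix such an $m$. It remains to see that $C$ cannot occur where \eqref{eq:weights} would apply to it.

\medskip

\emph{Step 2: $C$ is not a subquotient of $E:=H^{d+1}_c(X,\bL)$.} By \eqref{eq:affine} and \eqref{eq:les}, $E$ is a quotient of $\partial^d(X)$. By Lemma~\ref{lem:boundary}, the image $E_1$ of $B^d$ in $E$ is split, and $E/E_1$ is tame. If $C$ is a subquotient of $E$, it is therefore a quotient of some $E_2\subset E_1$. Then $F_0(E_2)$ embeds in $F_0(E_1)$ and surjects onto $F_0(C)$.

The kernel of $F_0(E_1)\to F_0(E)$ is a quotient of $F_1(E/E_1)$, so it is tame. By Lemma~\ref{lem:nontame}, its intersection with $F_0(E_2)$ maps to zero in $F_0(C)$. Hence $F_0(C)$ is a subquotient of $F_0(E)$. This contradicts Step 1 and \eqref{eq:weights}.

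\medskip

\emph{Step 3: $C$ is not a subquotient of the torsion submodule $M\subset H^d(X,\bL)$.} Let $M_1$ be the kernel of $M\to\partial^d(X)$. Its preimage in $H^d_c(X,\bL)$ is torsion-free, and agrees up to torsion with the image of $\partial^{d-1}(X)$. By Lemma~\ref{lem:boundary}, a power of $\cI$ maps this preimage into its torsion submodule. So $M_1$ is tame.

Let $M_2\subset M$ be the preimage of the image of $B^d$ in $\partial^d(X)$. Then $M_2/M_1$ is split and $M/M_2$ is tame. If $C$ is a subquotient of $M$, it is therefore a quotient of $M_3/M_1$, for some $M_1\subset M_3\subset M_2$. Then $F_1(M_3/M_1)$ surjects onto $F_1(C)$.

The cokernel of $F_1(M_3)\to F_1(M_3/M_1)$ embeds in $F_0(M_1)$, so it is tame. By Lemma~\ref{lem:nontame}, $F_1(M_3)$ still surjects onto $F_1(C)$. But $F_1(M_3)$ embeds in $F_1(H^d(X,\bL))$. Again this contradicts Step 1 and \eqref{eq:weights}.

\medskip

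Finally, $C$ is a subquotient of $\partial^d(X)$, by Lemma~\ref{lem:boundary}. By \eqref{eq:les} and Step 2, it is a subquotient of $H^d(X,\bL)$. By Step 3, it is a subquotient of $H^d(X,\bL)/\tors$.
\end{proof}

\begin{corollary}\label{cor:three}
Suppose that $\cJ_N$ kills $H_\lambda$ for all $\lambda$ with $|\lambda|$ odd. Then $H^i_c(X_3,\bL)/\tors$ is negligible for every $i$.
\end{corollary}

\begin{proof}
Write $M^{(r)}:=H^{6-r}(X_r,\bL)/\tors$. By Lemma~\ref{lem:boundary}, the cokernel of $H_c^{6-r}(X_r,\bL)\to M^{(r)}$ has a filtration with tame or torsion pieces. So, by Lemma~\ref{lem:pure}, $M^{(r)}$ is negligible as soon as the image of this map is. For $r=0$, the image is negligible by hypothesis and Lemma~\ref{lem:density}.

Suppose that $M^{(r)}$ is negligible, with $r\leq2$. By Proposition~\ref{prop:link}, $B$ has a finite filtration with negligible or small pieces. The module $B_0:=H^{d-1}_c(Y,\bL_Y)$ is torsion-free, so \eqref{eq:induced} shows that $B$ embeds in some $S_T^b$. Thus $B$ is negligible, by Lemma~\ref{lem:pure}.

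Now $S_T\otimes_\Lambda D(G)$ is the space of distributions on $\langle T\rangle\backslash G$, which contains $G_{r+1}$ as a closed submanifold. Embedding $B_0$ in a free module, we see that the continuous map
\[
B_0(-1)\otimes D(G_{r+1})\longrightarrow B\otimes D(G)
\]
is injective. It commutes with $\Gamma$, and hence with $\cE$. So $B_0$ is negligible, and therefore so is $M^{(r+1)}$.

The last step of the induction shows that $H^3_c(X_3,\bL)$ is negligible. For $i\neq 3$, the module $H^i_c(X_3,\bL)/\tors$ is tame, by \eqref{eq:affine}, \eqref{eq:les} and Lemma~\ref{lem:boundary}.
\end{proof}

\section{Counting rational curves with three nodes}\label{sec:three}

Let $Z:=\cM_{0,6}$, and write the three pairs of points as $(\infty,0)$, $(1,a)$ and $(u,v)$. Their cross-ratios are
\[
z_1=a,\qquad z_2=\frac vu,\qquad z_3=\frac{(u-1)(v-a)}{(u-a)(v-1)}.
\]
We have $G_3=(\{\pm1\}^3\times\Z_\ell^\times)\ltimes U$, where $U=\Z_\ell(1)^3$. The cover $Z\to X_3$ corresponds to the subgroup $G^\circ=\Z_\ell^\times\ltimes U$. Over $\overline\Q$, the $G^\circ$-torsor on $Z$ reduces to the $U$-torsor of $\ell$-power roots of $z_1,z_2,z_3$.

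Let $\Gamma_\infty:=\Gal(\overline\Q/\Q(\mu_{\ell^\infty}))$. A character $\chi$ of $U$ of finite order $n$ defines a rank one local system $L_\chi$ on $Z$ over $\Q(\mu_n)$. The cohomology of the regular local system of $U$ is a perfect complex over the commutative ring $\Lambda_U$, with a linear action of $\Gamma_\infty$. So, for each $w\in\Gamma_\infty$, there is a power series $t_w\in\Lambda_U$ such that
\[
t_w(\chi)=\Tr\big(w\mid H^\bullet_c(Z,L_\chi)\big)
\]
for all $\chi$, where $\Tr$ denotes the graded trace.

The involution that swaps all three pairs corresponds to $-1\in G_3$. It splits $H^\bullet_c(Z,L_\chi)$ as $E_\chi^+\oplus E_\chi^-$. Let $\rho_f$ be the $2$-adic representation attached to the newform of weight $4$ and level $8$,
\[
f=\eta(2\tau)^4\eta(4\tau)^4=\sum b(n)q^n=q-4q^3-2q^5+24q^7+\cdots.
\]

\begin{proposition}\label{prop:count}
Let $w$ be a commutator of two elements of $\Gamma_\infty$, and let $\chi_0$ be the character of order $2$ on each factor of $U$. Then $\Tr(w\mid E_\chi^+)=-1$ for all $\chi$, and
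\[
t_w(1)=-6,\qquad t_w(\chi_0)=-4-\Tr\rho_f(w).
\]
\end{proposition}

\begin{proof}
Given the $z_i$, the coordinate $u$ satisfies
\[
(u-1)(z_2u-z_1)=z_3(u-z_1)(z_2u-1).
\]
If $z_i\neq0,1$, this quadratic equation has nonzero leading and constant terms, and its roots give six distinct points. So $Z\to(\Gm\smallsetminus\{1\})^3$ is finite of degree $2$. Its deck transformation, $u\mapsto z_1/(z_2u)$, is our involution. Hence $E^+_\chi$ is, up to a twist by a character, a tensor product of the cohomologies of three Kummer sheaves on $\Gm\smallsetminus\{1\}$. Each of these has Euler characteristic $-1$ and one-dimensional constituents. This gives the first claim. The cohomology of $Z$ is of Tate type, with Euler characteristic $-6$, which gives the second.

Up to a twist by a character of $\Gamma$, which does not affect the trace of $w$, the local system $L_{\chi_0}$ is the quadratic Kummer sheaf of $z_1z_2z_3$. Let $p$ be an odd prime, let $\phi$ be the quadratic character of $\F_p$, and put $s_a:=\sum_{x\in\F_p}\phi\big(x(x-1)(x-a)\big)$. Summing over $u\neq v$ gives
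\[
\sum_{Z(\F_p)}\phi(z_1z_2z_3)=\sum_{a\neq0,1}\phi(a)\big(s_a^2-(p-3)\big).
\]
Written in terms of the Legendre family, the evaluation of ${}_4F_3(1)$ by Ahlgren and Ono \cite[Theorem~6]{AO00} states that
\[
\sum_{a\neq0,1}\phi(a)s_a^2=-b(p)-p-1.
\]
Since $\sum_{a\neq0,1}\phi(a)=-1$, the total is $-b(p)-4$. The last claim now follows from the Grothendieck--Lefschetz trace formula and the Chebotarev density theorem.
\end{proof}

\section{Proof of Proposition~\ref{prop:key}}

Suppose that $\cJ_N$ kills $H_\lambda$ for all $\lambda$ with $|\lambda|$ odd. We may assume $N\geq64$. For $\chi$ of order $n$, let $Q_\chi$ be the semisimplification of
\[
\Ind_{\Gal(\overline\Q/\Q(\mu_n))}^\Gamma E_\chi^-=\bigoplus_{b\in(\Z/n)^\times}E_{\chi^b}^-.
\]
Let $\mathbf G$ be the Zariski closure of the image of $\Gamma$ in $\GL(Q_\chi)$, and let $\mathbf S$ be the derived group of its identity component. The group $\mathbf S$ is semisimple and preserves each summand.

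\subsection{The adjoint action is almost inner}
Each $H^i_c(X_3,\bL)$, viewed over $\Lambda_{G^\circ}$, is obtained by extension of scalars from the odd part of the corresponding module for $Z$ and $\Lambda_U$. There is a nonzero $\theta\in\Lambda_U$ such that these $\Lambda_U$-modules are locally free at all conjugates of any $\chi$ with $\theta(\chi)\neq0$; we use here that their non-free locus is stable under $\Z_\ell^\times$. Fix such a $\chi$. By \eqref{eq:ss}, the induced representation above is then $\bigoplus_i(H^i_c(X_3,\bL)/\tors)\otimes W$, for a finite-dimensional $W$ induced from $\chi$. By Corollary~\ref{cor:three}, every irreducible summand $E$ of $Q_\chi$ is killed by $\cI$ or by $\cJ_N$.

Let $\mathfrak s_E$ be the image of the Lie algebra of $\mathbf S$ in $\End E$. It is the derived algebra of the span of the operators $\log\gamma$. The sum $\mathfrak a$ of a $\Gamma$-orbit of simple ideals of $\mathfrak s_E$ is an irreducible representation of $\Gamma$.

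We claim that every $x\in\Gamma$ has minimal polynomial of degree at most $N$ on $\mathfrak a$. If $\cJ_N$ kills $E$, this is Lemma~\ref{lem:capelli} applied to $\mathfrak a$. If $\cI$ kills $E$, the same lemma bounds the degree by $8$ on $E$, and hence by $64$ on $\End E$.

It follows that $x$ permutes the simple factors of $\mathbf S$ in cycles of length at most $N$. The outer automorphism groups of simple Lie algebras have exponent dividing $6$. Therefore, with $e:=6\cdot N!$,
\begin{equation}\label{eq:inner}
x^e\text{ acts on }\mathbf S\text{ by an inner automorphism, for all }x\in\Gamma.
\end{equation}

\subsection{Traces of commutators are constant}
The dimension of $E_\chi^-$ is bounded independently of $\chi$. So Jordan's theorem gives a $J$, independent of $\chi$, such that $J$-th powers commute in every finite subgroup of $\GL(E_\chi^-)$. By density, they commute in every algebraic subgroup whose identity component is a torus. Choose $\sigma_1,\sigma_2\in\Gamma_\infty$, and put
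\[
w:=[\sigma_1^{eJ},\sigma_2^{eJ}].
\]

By \eqref{eq:inner}, the image of $\sigma_i^e$ in $\mathbf G$ is $s_ic_i$, where $s_i\in\mathbf S$ and $c_i$ centralizes $\mathbf S$. The identity component of the centralizer is a torus, and $c_i$ preserves each summand $E_{\chi^b}^-$. So $c_1^J$ and $c_2^J$ commute, and $w$ maps into $\mathbf S$.

Now fix $x\in\Gamma$ with cyclotomic character $5$. By \eqref{eq:inner}, the elements $w$ and $x^ewx^{-e}$ are conjugate in $\mathbf S$, so they have the same trace on each graded piece of each summand. On the other hand, $x^e$ carries $E_\chi^-$ to $E_{\chi^\beta}^-$, where $\beta=5^{\pm e}$. Together with the first claim of Proposition~\ref{prop:count}, this gives
\[
t_w(\chi^\beta)=t_w(\chi)\qquad\text{whenever }\theta(\chi)\neq0.
\]
An element of $\Lambda_U$ is determined by its values at characters of finite order, and $\Lambda_U$ is a domain. So this equality is an identity of power series. In logarithmic coordinates, the substitution $\chi\mapsto\chi^\beta$ multiplies terms of degree $k$ by $\beta^k$. Since $\beta$ is not a root of unity, $t_w$ is constant.

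\subsection{Conclusion}
By Proposition~\ref{prop:count}, the equality $t_w(\chi_0)=t_w(1)$ says that
\begin{equation}\label{eq:final}
\Tr\rho_f\big([\sigma_1^{eJ},\sigma_2^{eJ}]\big)=2\qquad\text{for all }\sigma_1,\sigma_2\in\Gamma_\infty.
\end{equation}
The form $f$ has no complex multiplication. Indeed, the only possible fields are $\Q(\sqrt{-1})$ and $\Q(\sqrt{-2})$, the prime $7$ is inert in both, and $b(7)\neq0$. By Ribet's theorem \cite{Ribet77}, $\rho_f(\Gamma_\infty)$ therefore contains an open subgroup of $\mathrm{SL}_2(\Z_2)$. Choose $\sigma_1$ and $\sigma_2$ whose images are nontrivial upper and lower triangular unipotent matrices. Their $eJ$-th powers have nonzero off-diagonal entries $y_1$ and $y_2$, and their commutator has trace $2+y_1^2y_2^2$. This contradicts \eqref{eq:final}.

Proposition~\ref{prop:key} follows, and with it Theorems~\ref{thm:main} and~\ref{thm:inner}. \qed

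\end{document}
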